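# Chaotic solutions of the Doi–Onsager equation in steady shear flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homogeneous Doi–Onsager equation on the sphere has chaotic solutions in a steady simple shear flow. For an open set of concentrations, molecular shapes and shear rates, it has an invariant set which factors onto the full shift on two symbols. If an arbitrarily weak stretching along the vorticity axis is added, it has a Lorenz attractor. No closure approximation is made. We work near the turning point of the nematic branch, where the kernel of the linearized operator is three dimensional. A factorization of this operator allows us to compute the Hilbert expansion of the reduced flow to second order. The delicate step is that the mechanism producing the horseshoe is degenerate at leading order, and appears only through the sign of a correction term.

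## 1. Introduction

### 1.1. The Doi–Onsager equation in a steady flow

Let $f(m,t)$, $m\in\mathbb S^2$, be the orientational probability density of rod-like molecules in a flow with constant traceless velocity gradient $\kappa$. With the Maier–Saupe potential, the Doi–Onsager equation [6] reads

$$
\partial_tf=\nabla\cdot(\nabla f+f\nabla\mathcal U_\alpha f)-\nabla\cdot\big(f(Wm+P_mEm)\big),\qquad 
\mathcal U_\alpha f=\alpha\int_{\mathbb S^2}|m\times m'|^2f(m')\,dm'. \tag{1.1}
$$

Here $\nabla$ is the gradient on the sphere, $P_m=I-m\otimes m$, and

$$E=\tfrac a2(\kappa+\kappa^T),\qquad W=\tfrac12(\kappa-\kappa^T).$$

The parameter $\alpha$ measures the concentration. The shape parameter is $a=(\varkappa^2-1)/(\varkappa^2+1)$ for spheroids of aspect ratio $\varkappa$. Simple shear with Deborah number $\varepsilon$ corresponds to $\kappa=\varepsilon\,e_1\otimes e_2$.

For $\kappa=0$, (1.1) is a gradient flow. Its equilibria have the form $h_{\eta,n}\propto e^{\eta(m\cdot n)^2}$, and those with $\eta\ne0$ exist exactly for $\alpha\ge\alpha_*\approx6.73$ [7, 16].

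### 1.2. Rheological chaos

Simulations of (1.1) in shear show periodic responses known as tumbling, wagging and kayaking [14]. Grosso, Keunings, Crescitelli and Maffettone [10] found numerically that a steady shear can also produce a chaotic response. See also [8], and [18] for a tensor model.

Rigorous work has concentrated on steady and periodic states. He, Le Bris and Lelièvre [12] proved convergence to a periodic solution for a two-dimensional closure of (1.1). Chillingworth, Forest, Lauterbach and Wulff [5] proved the existence and stability of kayaking orbits for tensor models. Asymptotic studies of the kinetic equation in weak shear include [22]. To our knowledge, chaos in a steady flow has not been proved for (1.1), or for its closures.

### 1.3. From the kinetic equation to three-dimensional dynamics

Our starting point is the method by which Wang, Zhang and Zhang [21] justified the small Deborah number limit. They factor the linearized operator as $\mathcal G=-\mathcal A\mathcal H$, with $\mathcal A$ positive and $\mathcal H$ the Hessian of the free energy. They then solve the Hilbert expansion by testing against $\mathcal A^{-1}\operatorname{Ker}\mathcal H$. At a stable nematic state this kernel has dimension two, which leaves no room for chaos. We apply the method at $\alpha_*$, where the kernel has dimension three. The proof has three parts.

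1. We reduce (1.1) to an equation for the director and one amplitude, and determine the signs of its coefficients (Sections 3–5).
2. In simple shear we find a slow-fast regime with two nearby canards, that is, orbits which pass from an attracting to a repelling slow manifold. They generate a horseshoe (Section 6).
3. Near the vorticity axis we obtain the Shimizu–Morioka system as a scaling limit (Section 7).

Canards were introduced in [2], and their role in creating horseshoes is known from the forced van der Pol equation [11, 15]. The connection between symmetric triple zero eigenvalues and Lorenz attractors is due to Shil'nikov, Shil'nikov and Turaev [19]. Invariant manifolds were used for mean-field equations on the circle in [9].

## 2. Presentation of main results

Let $a_*$ be the reciprocal of the tumbling parameter $\lambda$ at $\alpha_*$, defined in (4.3). We shall see that $0.688<a_*<0.72$, which corresponds to an aspect ratio of about $2.4$.

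### 2.1. Simple shear

**Theorem 2.1.** *Let $\kappa=\varepsilon\,e_1\otimes e_2$. Every neighborhood of $(\alpha_*,a_*,0)$ contains a nonempty open set of parameters $(\alpha,a,\varepsilon)$, with $\varepsilon>0$, for which the following holds. Equation (1.1) has a compact invariant set of smooth positive probability densities, with a cross-section whose return map factors continuously onto the full shift on $\{0,1\}^{\mathbb Z}$. Every periodic sequence is realized by a periodic solution. In particular, (1.1) has positive topological entropy and infinitely many periodic orbits.*

### 2.2. Shear with weak stretching

Lorenz attractors of three-dimensional flows are understood in the sense of Afraimovich, Bykov and Shil'nikov [1]. Such an attractor lies in a trapping region and persists under small smooth perturbations of the vector field. We say that (1.1) has a Lorenz attractor if its flow has one on a three-dimensional, locally invariant, exponentially attracting manifold of probability densities. Every solution starting $H^2$-close to the attractor then converges exponentially in $H^1$ to a trajectory in the trapping region.

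**Theorem 2.2.** *There is $e_0>0$ with the following property. For every small $\varepsilon>0$ there are $\alpha=\alpha_*+O(\varepsilon^2)$ and $a=a_*+O(\varepsilon^2)$ such that (1.1) with*

$$\kappa=\varepsilon\,e_1\otimes e_2+\varepsilon^2e_0\operatorname{diag}(-\tfrac12,-\tfrac12,1)$$

*has a Lorenz attractor. The same holds for all nearby $\alpha$ and $a$ and all nearby traceless $\kappa$.*

**Remark 2.3.** The flow enters (1.1) only through $(E,W)$. Hence both theorems give chaotic steady flows for every $a\neq0$, including $a=1$, although these flows are not close to simple shear unless $|a|$ is close to $a_*$. The stretching in Theorem 2.2 can be replaced by a weak aligning field along $e_3$.

**Remark 2.4.** We do not claim that the set in Theorem 2.1 is attracting, and we do not treat the moderate shear rates of [8, 10]. Theorem 2.2 uses the computer-assisted theorem of [4]. Theorem 2.1 does not.

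## 3. Spectral analysis at the turning point

Put $s=m_3^2$, $r=1-s$, $h=h_{\eta,e_3}$, and

$$\langle g\rangle=\int gh\,dm,\qquad [g]=\frac{\langle rsg\rangle}{\langle rs\rangle},\qquad \tau=\langle r\rangle,\qquad L=\Delta+\eta\nabla s\cdot\nabla .$$

The operator $L$ is symmetric for $\langle\cdot\rangle$, and $\operatorname{Cov}$ denotes covariance for $\langle\cdot\rangle$. For $\eta\neq 0$, $h$ is an equilibrium if and only if $\alpha\langle rs\rangle=1$. The function $\eta\mapsto1/\langle rs\rangle$ has exactly one critical point, where it takes its minimum $\alpha_*$ ([16], [21, Lemma 4.2]). From now on $\eta$ denotes this turning point.

**Lemma 3.1.** *We have $2.17<\eta<2.19$, $0.4497<\tau<0.4518$, and*

$$[r]=\tau,\qquad \operatorname{Cov}(r,r)=\operatorname{Cov}(r,r^2)=\frac2{3\alpha_*},\qquad 1-\frac{\alpha_*}4\langle r^2\rangle=\frac{\eta\tau}2,$$

$$\eta[rs]=2-\tfrac72\tau,\qquad \nu:=[r^2]-\tau^2=\frac{3\tau-1}{3\eta}.$$

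*Proof.* For any value of $\eta$, the identities $\langle Lr\rangle=\langle Lr^2\rangle=0$ read

$$2\eta\langle rs\rangle=2-3\tau,\qquad 2\eta\langle r^2s\rangle=4\tau-5\langle r^2\rangle .$$

Hence $2\eta\operatorname{Cov}(r,rs)=5\langle rs\rangle-3\tau(1-\tau)$. The turning point is the zero of $\operatorname{Cov}(r,rs)$. There $[r]=\tau$ and $\langle rs\rangle=\frac35\tau(1-\tau)$, which gives the first line.

The weight of $[\cdot]$ is proportional to $rs^{1/2}e^{-\eta r}dr$. Integrating the derivative of $r^2s^{3/2}e^{-\eta r}$ gives $\eta[rs]$, and $\nu$ follows.

Finally, $\tau=1-I_1/I_0$ with $I_k=\sum_j\eta^j/(j!(2j+2k+1))$, and $\tau$ decreases in $\eta$. Its values at $2.17$ and $2.19$ are $0.45176$ and $0.44978$, to within $10^{-5}$. Thus $5(2-3\tau)-6\eta\tau(1-\tau)$ changes sign between these points. ∎

Write $\mathcal U=\mathcal U_{\alpha_*}$ and $\phi=s-\langle s\rangle=\tau-r$. As in [21], the linearization of (1.1) at $h$ for $\kappa=0$ is

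$$\mathcal G=-\mathcal A\mathcal H,\qquad \mathcal Ag=-\nabla\cdot(h\nabla g),\qquad \mathcal Hw=w/h+\mathcal Uw .$$

On functions of mean zero, $\mathcal G$ has compact resolvent and is self-adjoint for the inner product $\int w\,\mathcal A^{-1}w'$. For $e\perp e_3$ define

$$\psi_e=\mathcal A^{-1}\big(2\eta\,m_3(m\cdot e)h\big),\qquad \psi_0=\mathcal A^{-1}(\phi h).$$

**Proposition 3.2.** *The kernel of $\mathcal G$ is spanned by $m_1m_3h$, $m_2m_3h$ and $\phi h$. Its spectrum is strictly negative on the invariant complement*

$$Y=\Big\{w:\ \int w=\int w\psi_0=\int w\psi_e=0\ \text{ for all }e\perp e_3\Big\}.$$

*Proof.* If $\langle\varphi\rangle=0$, then $\mathcal H(h\varphi)=\varphi-\alpha_*m\cdot\langle\varphi\,m\otimes m\rangle m$. Modulo constants, this map is the identity on functions orthogonal to the quadratic polynomials. It multiplies

- $\phi$ by $1-\frac32\alpha_*\operatorname{Cov}(r,r)=0$;
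- $m_1m_3$ and $m_2m_3$ by $1-\alpha_*\langle rs\rangle=0$;
- $m_1^2-m_2^2$ and $m_1m_2$ by $1-\frac{\alpha_*}4\langle r^2\rangle=\eta\tau/2>0$.

Since $\int\mathcal Gw\,\mathcal A^{-1}w=-\int w\mathcal Hw$, the proposition follows. ∎

By symmetry, $\psi_e=m_3(m\cdot e)\,p(r)$, where $p$ is the unique smooth solution on $[0,1]$ of

$$4rs\,p''+(8-14r-4\eta rs)p'-(6+2\eta-4\eta r)p=-2\eta. \tag{3.1}$$

**Lemma 3.3.** *On $[0,1]$ we have $p>0$ and $\frac15<p'<\frac12$.*

*Proof.* The series $\sum c_jr^j$ solves (3.1) if the ratios $\rho_j=c_j/c_{j-1}$ satisfy

$$\rho_j=\frac{4\eta j}{4j^2+10j+6+2\eta(2j+1)-4(j+1)(j+2)\rho_{j+1}},\qquad c_0=\frac{2\eta}{6+2\eta-8\rho_1}.$$

Each map $\rho_{j+1}\mapsto\rho_j$ is increasing. It preserves $[0,\frac25]$, because $2.4j^2+(5.2-6\eta)j+2.8+2\eta>0$ for $j\ge1$. A monotone limit of truncations therefore gives a solution with $0<\rho_j\le\frac25$. The series converges for $|r|<\frac52$, so it equals $p$.

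Starting from $\rho_5>0$ and using $\eta>2.17$, we find successively

$$\rho_4>0.23,\quad \rho_3>0.31,\quad \rho_2>0.355,\quad \rho_1>0.354,\quad c_0>0.578.$$

Thus $p'\ge c_1>\frac15$ and $p(1)>0.87$. By (3.1), $p'\le p'(1)=\frac16\big(2\eta-(6-2\eta)p(1)\big)<\frac12$. ∎

## 4. The Hilbert expansion on the center manifold

Let $\varrho=\alpha-\alpha_*$. For a unit vector $n$ put $N=n\cdot En$ and $d=P_nEn$. A star $*$ denotes a constant whose value will not matter.

**Proposition 4.1.** *Fix a large integer $k$. For small $(\varrho,E,W)$, equation (1.1) has a locally invariant, exponentially attracting manifold of positive densities near $\{h_{\eta,n}\}$. It is parametrized by a small amplitude $\sigma$ and a director $\pm n$. The reduced equations are $C^k$ in all variables, are equivariant under $O(3)$, and have the form*

$$\dot\sigma=B\Big(N+\frac{4\eta}{3\alpha_*}\varrho+\Gamma|d|^2\Big)-K\sigma^2+*|E|^2+*\sigma^3+(*\varrho+*N)\sigma+q(\varrho,N)+\mathcal R_1, \tag{4.1}$$

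$$\dot n=Wn+(\lambda+\lambda_1\sigma+*\sigma^2+*\varrho+*N)\,d+b\,P_nE^2n+\mathcal R_2. \tag{4.2}$$

*Here $q$ is a quadratic form. The remainders vanish to third order in $(\sigma,\varrho,E,W)$. The term $\mathcal R_1$ contains no $\sigma^3$ term. The term $\mathcal R_2$ vanishes for $E=0$ and contains no $\sigma^2E$ term.*

To state the coefficients, set $\gamma_0=\langle\phi\psi_0\rangle>0$ and

$$\lambda=\frac1{[p]},\qquad c=\lambda^2[p^2],\qquad \omega=r(3+2\eta s). \tag{4.3}$$

Define a linear functional $\{\cdot\}$ on functions of $r$ by

$$\{\Phi'\}=\tfrac32\alpha_*\operatorname{Cov}(r,\Phi). \tag{4.4}$$

The proof will show that

$$B=\frac1{2\alpha_*\gamma_0},\qquad K=-\frac{\langle\phi^3\rangle}{2\gamma_0},\qquad \lambda_1=\frac{\lambda\Theta_0}{2\eta},\qquad b=\frac{\lambda\Theta_2}{2\eta^2\tau}, \tag{4.5}$$

$$\Theta_0=-2+\lambda[(\omega-2)p^2]+2\eta[(c-\lambda p)\phi],\qquad \Theta_2=2-\tfrac\lambda2[\omega p^2]+\eta[(c-\lambda p)r], \tag{4.6}$$

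$$\Gamma=\frac1{3\eta^2\tau^2}+\frac\lambda3\{c-\lambda p+cp(1-2r)\}. \tag{4.7}$$

We use the center manifold theorem in the following form ([13, §6.1], [20]).

**Lemma 4.2.** *Consider $\dot u=\mathcal Gu+N_1(u,\zeta)$, $\dot\zeta=N_2(u,\zeta)$, with $u\in Y\cap H^2$ and $\zeta\in\mathbb R^l$. Suppose that $(N_1,N_2)$ takes values in $(Y\cap H^1)\times\mathbb R^l$, is smooth and bounded with all its derivatives, and has a sufficiently small Lipschitz constant. Then the complete trajectories with bounded $u$ fill the graph of a $C^k$ function $u=\Sigma(\zeta)$, and $\|\Sigma\|\le C\sup\|N_1\|$. For $t\ge0$, every trajectory stays within $Ce^{-t/C}\|u(0)-\Sigma(\zeta(0))\|$ of a trajectory on the graph.*

*Proof of Proposition 4.1.* **Step 1. The moving frame.** By the implicit function theorem, a density near $\{h_{\eta,n}\}$ can be written as

$$f(Rm)=h(m)+w(m),\qquad R\in O(3),\quad w=\sigma\phi h+w^\perp,\quad w^\perp\in Y,$$

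with $w$ small and $\pm n=\pm Re_3$ uniquely determined. Let the frame move by

$$\dot R=WR+R\Omega_\xi,\qquad \Omega_\xi=\xi\otimes e_3-e_3\otimes\xi,\qquad \xi\perp e_3.$$

Then $\dot n=Wn+R\xi$, and (1.1) becomes

$$\partial_tw=\mathcal Gw-\mathcal A\psi_\xi+\Omega_\xi m\cdot\nabla w+\nabla\cdot(w\nabla\mathcal Uw)-\nabla\cdot\big((h+w)\nabla V\big), \tag{4.8}$$

where $V=\frac12m\cdot R^TERm-\frac\varrho{\alpha_*}\mathcal U(h+w)$. Testing with $\psi=\psi_e$ and $\psi=\psi_0$ gives

$$\int\psi\,(\dot\sigma\phi h+\mathcal A\psi_\xi)=\langle\nabla V\cdot\nabla\psi\rangle+\int w\,\big(\nabla(V-\mathcal Uw)-\Omega_\xi m\big)\cdot\nabla\psi. \tag{4.9}$$

These equations determine $\xi$ and $\dot\sigma$ as smooth functions of size $O(|(\varrho,E,W)|+\|w\|^2)$.

Write $(\varrho,E,W)=\delta_0\pi$ and adjoin the equation $\dot\pi=0$. Cut off the nonlinear terms outside $\|w^\perp\|,|\sigma|,|\pi|\le\delta_0$ and outside a bounded neighborhood of $O(3)$, using invariant norms. Their Lipschitz constant is then $O(\delta_0)$. Lemma 4.2 applies with $u=w^\perp$ and $\zeta=(\sigma,R,\pi)$. Since $\Sigma=O(\delta_0^2)$, the cutoff is inactive on the graph for small $\sigma$ and $\pi$, and the densities are positive.

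The graph is unique, so it inherits all symmetries. In particular, the flow depends on $R$ only through $\pm n$. If $E=0$, the equation for $w$ involves neither $R$ nor $W$, so $w$ is axisymmetric on the graph and $\xi=0$. By equivariance, the $\sigma^3$ term of $\dot\sigma$ is independent of $n$, and the $\sigma^2E$ term of $\dot n$ is a multiple of $\sigma^2d$. It remains to compute the terms of degree one and two. We do so at $R=I$.

**Step 2. First order.** Let $E_\perp$ be the traceless part of the upper $2\times2$ block of $E$. Then

$$E_\perp d=P_nE^2n-\tfrac12Nd,\qquad |E_\perp|^2=|E|^2-2|d|^2-\tfrac32N^2. \tag{4.10}$$

Modulo constants, the linear part of $V$ is

$$V_1=\Big(\tfrac34N+\tfrac\eta{\alpha_*}\varrho\Big)s+m_3(m\cdot d)+\tfrac12m\cdot E_\perp m.$$

Since $\langle m_1^2m_3^2\rangle=1/(2\alpha_*)$, equation (4.9) gives $\xi_1=\lambda d$ and $\dot\sigma_1=B(N+\frac{4\eta}{3\alpha_*}\varrho)$.

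By (4.8), the linear part $w_1=h\varphi$ of $w$ solves $\mathcal Hw_1=V_1-\lambda\psi_d-\dot\sigma_1\psi_0$ modulo constants. The proof of Proposition 3.2 yields

$$\varphi=\sigma\phi+\dot\sigma_1\varphi_*+(c-\lambda p)\,m_3(m\cdot d)+\frac1{\eta\tau}\,m\cdot E_\perp m .$$

Here $\varphi_*$ is a fixed axisymmetric function. The value of $c$ is forced by $\int w_1\psi_e=0$.

**Step 3. Second order.** We have $V_1-\mathcal Uw_1=\varphi+\lambda\psi_d+\dot\sigma_1\psi_0$ modulo constants. Hence the quadratic part of the right side of (4.9) is

$$\tfrac12\int\varphi^2\mathcal A\psi+\lambda\langle\varphi\,\mathbf j\cdot\nabla\psi\rangle,\qquad \mathbf j=\nabla\psi_d-\Omega_dm, \tag{4.11}$$

up to terms with a factor $\dot\sigma_1$ or $\varrho$. By axial symmetry, all terms with such a factor are absorbed in the starred terms and in $q$. To evaluate the others it suffices to take $d=e=e_1$. Put $\mathcal L=\Omega_{e_1}m\cdot\nabla=m_3\partial_1-m_1\partial_3$.

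First let $\psi=\psi_{e_1}=m_1m_3p$. The left side of (4.9) is $\frac{\eta}{\alpha_*\lambda}\xi\cdot e_1$. Let $\chi$ be the part of $\varphi$ which is even under $(m_1,m_2)\mapsto-(m_1,m_2)$. By parity and integration by parts, (4.11) equals

$$2\eta\langle\chi(c-\lambda p)m_1^2s\rangle+\tfrac\lambda2\langle\psi^2L\chi\rangle+\lambda\langle\psi\mathcal L\chi\rangle .$$

- For $\chi=\phi$ we have $L\chi=2(\omega-2)$ and $\mathcal L\chi=-2m_1m_3$. The result is $\Theta_0/(2\alpha_*)$.
- For $\chi=m_1^2-m_2^2$ we have $L\chi=-2(3+2\eta s)\chi$ and $\mathcal L\chi=2m_1m_3$. The result is $\Theta_2/(2\alpha_*)$.

With (4.10), this gives $\lambda_1$ and $b$.

Now let $\psi=\psi_0$ and $G=d\psi_0/ds$. The left side of (4.9) is $\gamma_0\dot\sigma$. The term $\sigma\phi$ of $\varphi$ contributes $\frac12\langle\phi^3\rangle\sigma^2$. The term containing $E_\perp$ contributes

$$\frac{\langle r^2\phi\rangle}{8\eta^2\tau^2}|E_\perp|^2=-\frac1{2\alpha_*}\,\frac{|E_\perp|^2}{6\eta^2\tau^2}.$$

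For the term $cm_1m_3-\lambda\psi_{e_1}$ we use $\mathcal L\psi_0=-2m_1m_3G$ and

$$\langle\psi_{e_1}\nabla\psi_{e_1}\cdot\nabla\psi_0\rangle=\tfrac12\langle\psi_{e_1}^2\phi\rangle,\qquad 
\langle m_1m_3\nabla\psi_{e_1}\cdot\nabla\psi_0\rangle=\big\langle m_1m_3\psi_{e_1}\big(\phi+2G(1-2r)\big)\big\rangle .$$

Its contribution is

$$\frac{|d|^2}{2\alpha_*}\Big(\frac{c^2}2[\phi]+2\lambda\big[G\,(c-\lambda p+cp(1-2r))\big]\Big).$$

Here $[\phi]=0$. Also $6[G\Phi']=\{\Phi'\}$, because $\langle\nabla\psi_0\cdot\nabla\Phi\rangle=\langle\phi\Phi\rangle$. Using (4.10) again, we obtain (4.7). ∎

## 5. Signs of the coefficients

**Proposition 5.1.** *We have $0.688<a_*=1/\lambda<0.72$, and*

$$B>0,\qquad K>0,\qquad \lambda_1<0,\qquad b>0,\qquad \Gamma>b/\lambda .$$

Only the last inequality is delicate, and it is used only in Section 7. Its proof relies on the following lemma.

**Lemma 5.2.** *The functional $\{\cdot\}$ is a probability average, with $\{r\}=\frac12$ and $\{r^2\}=\frac13-\frac\nu2$. Moreover, $\{g\}\ge[g]$ for increasing $g$.*

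*Proof.* Two increasing functions have nonnegative covariance, so $\{\cdot\}$ is positive. The moments follow from Lemma 3.1 and $\operatorname{Cov}(r,r^2s)=\nu/\alpha_*$. Next, $[\Phi']=\frac{\alpha_*}4\langle\Phi Ls\rangle$, which gives

$$\{\Phi'\}-[\Phi']=\eta\langle\Phi\,(1-\alpha_*rs)\rangle.$$

The function $1-\alpha_*rs$ is orthogonal to $1$ and $r$, and has the sign pattern $+,-,+$. So the right side is nonnegative for convex $\Phi$. ∎

*Proof of Proposition 5.1.* Clearly $B>0$. Also $K>0$, since $\langle\phi^3\rangle=-(1-2\tau)\operatorname{Cov}(r,r)$.

Put $\gamma=[rp]-\tau[p]$. By Lemmas 3.1 and 3.3, $0.053<\nu<0.055$ and $\nu/5\le\gamma\le\nu/2$. The first two terms of (3.1) have $[\cdot]$-average zero. Hence

$$[p]=\frac{1+2\gamma}{3/\eta+1-2\tau}\in(0.688,\,0.72),\qquad 1.38<\lambda<1.454,\qquad 0\le c-1\le\tfrac12\lambda^2\gamma<0.03 .$$

It follows that $\lambda[p^2]=c[p]<0.742$ and $\eta\lambda\gamma<0.088$. We also have

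$$0\le\omega<3.11,\qquad [(c-\lambda p)\phi]=\lambda\gamma,\qquad [(c-\lambda p)r]=(c-1)\tau-\lambda\gamma.$$

Therefore

$$\Theta_0<-2+1.11\cdot0.742+0.176<0,\qquad \Theta_2>2-\tfrac12\cdot3.11\cdot0.742-0.088>0.$$

This proves $\lambda_1<0<b$.

We turn to the last inequality. The function $\omega$ is concave, with $\omega(0)=0$ and $\omega(1)=3>[\omega]=4(1-\tau)$. So $\omega-[\omega]$ changes sign once, from negative to positive. Since $p$ is positive and increasing, $[\omega p^2]\ge[\omega][p]^2$. Moreover,

$$\eta[(c-\lambda p)r]\le-\eta\lambda\gamma\,(1-\lambda\tau/2)<-0.021.$$

Thus $\Theta_2<2-2(1-\tau)[p]-0.021<1.23$, and

$$\frac1{3\eta^2\tau^2}-\frac b\lambda=\frac1{2\eta^2\tau}\Big(\frac2{3\tau}-\Theta_2\Big)>\frac{1.475-1.23}{4.34}>0.056 .$$

Lemma 5.2, applied to $g=r/2-p$, gives $\{p\}\le[p]+\frac12(\frac12-\tau)$. Since $p'<\frac12$, we also have $\{p(2r-1)\}\le\{r^2\}-\frac14=\frac1{12}-\frac\nu2$. Hence

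$$\frac\lambda3\{c-\lambda p+cp(1-2r)\}\ge-\frac\lambda3\Big(\frac\lambda2\big(\tfrac12-\tau\big)+c\big(\tfrac1{12}-\tfrac\nu2\big)\Big)>-0.047 .$$

Adding the last two estimates gives $\Gamma>b/\lambda$. ∎

From now on we write

$$\ell=-\tfrac12a_*\lambda_1>0,\qquad D=\tfrac12(e_1\otimes e_2+e_2\otimes e_1),\qquad W_0=\tfrac12(e_1\otimes e_2-e_2\otimes e_1).$$

## 6. The horseshoe in simple shear

### 6.1. The slow-fast system

Let $E=\varepsilon aD$ and $W=\varepsilon W_0$. Near $n=e_1$, on the side $n_3>0$, we use the coordinates $\Pi=n_1n_2$ and $X=n_3^2$, and we put $S=1-X$. The reduced field commutes with the reflection $n_3\mapsto-n_3$. It is therefore regular in these coordinates up to $X=0$, and $\dot X$ is divisible by $X$.

We have $N=\varepsilon a\Pi$ and $|d|^2=\varepsilon^2a^2(S/4-\Pi^2)$. Apart from $\mathcal R_2$, equation (4.2) reads

$$\varepsilon^{-1}\dot\Pi=-\tfrac12\sqrt{S^2-4\Pi^2}+\Lambda\big(\tfrac12S-2\Pi^2\big)+\tfrac12\varepsilon a^2bX\Pi,\qquad 
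\varepsilon^{-1}\dot X=-2X\big(\Lambda\Pi+\tfrac14\varepsilon a^2bS\big),$$

where $\Lambda=a(\lambda+\lambda_1\sigma+*\sigma^2+*\varrho+*N)$.

For small $\theta>0$ and bounded $\mu$, set

$$\Pi=\theta y,\qquad \sigma=\frac{\theta^2z}\ell,\qquad a=a_*(1+2\theta^2\mu),\qquad \varepsilon=\frac{K\theta^3}{Ba_*\ell^2},\qquad \frac{4\eta B}{3\alpha_*}\varrho=\frac{K\theta^4}{2\ell^2},$$

and take $\varepsilon\theta t$ as the new time. Put

$$\delta=\frac{\theta^2}{Ba_*\ell},\qquad \beta=\frac{Ka_*^2b}{2\ell}>0.$$

By Proposition 4.1, $\mathcal R_1=O(\theta^7)$ and $\mathcal R_2=O(\theta^8)$. We obtain

$$
\begin{aligned}
\delta\dot z&=F:=\tfrac12+y-z^2+\delta(R_0+AS)+O(\theta^3),\\
\dot y&=S(\mu-z+\delta R_1)+\Big(\frac1S-2\Big)y^2+\theta^2\Big(\frac{y^4}{S^3}-4(\mu-z)y^2\Big)+\delta\beta Xy+O(\theta^3),\\
\dot X&=-2X\big(y+O(\delta)\big).
\end{aligned} \tag{6.1}
$$

Here $A$ is a constant, and $R_0,R_1$ are polynomials in $(z,y,\mu)$ which do not depend on $X$. Each remainder is the indicated power of $\theta$ times a function of $(z,y,X,\mu,\theta)$ with many bounded derivatives, since $k$ is large.

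The surface $y=z^2-\frac12$ is attracting for $z>0$ and repelling for $z<0$. The next proposition identifies the quantity which decides how an orbit passes the fold $z=0$. Let

$$V_0(z)=-\tfrac12(1-z+z^3),\qquad x_*=\tfrac12+\beta .$$

**Proposition 6.1.** *One can choose $\mu=\frac14+O(\delta)$ and a function $V_\theta=V_0+O(\delta)$ such that the following holds. Put $X=\delta x$ and $\Psi=\dot z-SV_\theta(z)$. Then, uniformly for bounded $(z,y,x)$,*

$$\delta\dot\Psi=\big(-2z+O(\delta)\big)\Psi+\delta^2M(z,x)+O(\theta^5), \tag{6.2}$$

*where $M$ is $C^1$, is independent of $\theta$, and satisfies*

$$M(0,x)=\tfrac14\big((x-x_*)^2-(x_*/10)^2\big). \tag{6.3}$$

*Proof.* Differentiating $\delta\Psi=F-\delta SV_\theta$ gives

$$\delta\dot\Psi=F_z\dot z+F_y\dot y+F_X\dot X-\delta SV_\theta'\dot z+\delta\dot XV_\theta. \tag{6.4}$$

On the surface $\Psi=0$ we have $\dot z=SV_\theta$ and

$$y=z^2-\tfrac12+\delta(SV_\theta-R_0-AS)+O(\theta^3). \tag{6.5}$$

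Denote by $SQ(z,X)$ the value of the right side of (6.4) on this surface. At fixed $(z,X)$, the variable $y$ differs from (6.5) by $O(\delta\Psi)$, and $F_z=-2z+O(\delta)$. Hence

$$\delta\dot\Psi=(-2z+O(\delta))\Psi+SQ.$$

For $\theta=X=0$ we have $Q=-2zV_\theta+\mu-z-(z^2-\frac12)^2$. This vanishes for $\mu=\frac14$ and $V_\theta=V_0$. Keep $X=0$ and expand $\mu$ and $V_\theta$ in powers of $\theta$. At order $j$ we must solve $-2zV_j+\mu_j=g_j(z)$ with $g_j$ known. We take $\mu_j=g_j(0)$ and divide by $z$. There is no term of order $\theta$. We thus obtain $\mu_\theta$ and $V_\theta$ for which $Q(z,0)=O(\theta^5)$.

For $\theta=0$ and general $X$,

$$Q=\mu-\tfrac14+(z^2-\tfrac12)^2X^2/S^2 .$$

There is no term linear in $X$; this is the degeneracy mentioned in the abstract. Taking $\mu=\mu_\theta+\delta^2\mu'$ and $X=\delta x$, we get (6.2) with

$$M=\mu'+q_1(z)x+(z^2-\tfrac12)^2x^2,$$

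where $q_1$ is the coefficient of $\delta X$ in $Q$.

At $z=0$ we have, to leading order, $y=-\frac12$, $V_\theta=-\frac12$, $V_\theta'=\frac12$ and $\dot X=X$. After division by $S$, the five terms of (6.4) contribute to $q_1(0)$ as follows:

$$0,\qquad \big(\tfrac12+A\big)-\tfrac\beta2,\qquad -A,\qquad -\tfrac14,\qquad -\tfrac12 .$$

Only the second needs explanation. The part $\frac12+A$ comes from inserting (6.5) into $(1/S-2)y^2/S=-y^2(1-X^2/S^2)$. The part $-\beta/2$ comes from $\delta\beta Xy$. The $\theta^2$ term in $\dot y$ contributes a multiple of $4y^4-4\mu y^2=0$. The factor $F_y-1=O(\delta)$ contributes nothing, since $\dot y/S=O(\delta+X^2)$ at $z=0$.

Thus $q_1(0)=-x_*/2$, and the choice $\mu'=\frac{99}{400}x_*^2$ gives (6.3). ∎

### 6.2. Passage through the fold and return

The only real zero of $V_0$ is $-H_*$, with $H_*\approx1.32$, and $V_0<0$ on $(-H_*,\infty)$. Define

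$$\Phi(z)=\int_0^z\frac{2-4\zeta^2}{1-\zeta+\zeta^3}\,d\zeta,\qquad J(H)=\Phi(H)-\Phi(-H),\qquad \Xi=\ln x+\Phi(z).$$

Let $H_1=1/\sqrt2$. Pairing $\zeta$ with $-\zeta$ and using $\frac1{1+g}+\frac1{1-g}\ge2$ for $|g|<1$, we get

$$J(H_1)\ge\int_{-H_1}^{H_1}(2-4\zeta^2)\,d\zeta>1.$$

On the other hand, $J(H)\to-\infty$ as $H\uparrow H_*$. We fix $H_1<H_2<H_3<H_*$ with $J(H_2)<-1$.

Consider the tube

$$\mathcal T=\{-H_3\le z\le2,\ |\Psi|\le\delta\}.$$

In $\mathcal T$, for bounded $x$, we have $\dot z=V_0+O(\delta)$ and $y=z^2-\frac12+O(\delta)$. Hence $z$ decreases and $\dot\Xi=O(\delta)$, so $\ln x$ stays bounded. By (6.2), orbits cross the faces $\Psi=\pm\delta$ strictly inwards where $z\ge\sqrt\delta$, and strictly outwards where $z\le-\sqrt\delta$.

Let $\Xi_1<\Xi_2<\Xi_3$ be the logarithms of $0.8x_*$, $x_*$ and $1.2x_*$. By (6.3), the signs of $M(0,e^{\Xi_j})$ are $+,-,+$. Note that $\Xi_3-\Xi_1<\frac12$. Our cross-section is the rectangle

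$$\mathcal S=\{z=\tfrac12,\ |\Psi|\le\delta,\ \Xi_1\le\Xi\le\Xi_3\}.$$

In what follows, $o(1)$ refers to $\theta\to0$ and is uniform in the initial point.

**Lemma 6.2.** *An orbit starting in $\mathcal S$ leaves $\mathcal T$ at a point with $z<-\sqrt\delta$, and this point depends continuously on the initial point. If initially $\Xi=\Xi_1$ or $\Xi=\Xi_3$, the orbit leaves through the face $\Psi=\delta$ at $z=o(1)$. If $\Xi=\Xi_2$, it leaves through the face $\Psi=-\delta$ at $z=o(1)$.*

*Proof.* Put $U(z)=\int_0^z2\zeta/|V_0(\zeta)|\,d\zeta$. This function is positive for $z\ne0$ and equals $2z^2+O(z^3)$. In $\mathcal T$, equation (6.2) becomes

$$\frac{d\Psi}{dz}=\Big(\frac{U'}\delta+O(1)\Big)\Psi+\delta\,\frac{M+O(\theta)}{V_0}.$$

Therefore, with a factor $g(z)=e^{O(|z|)}$,

$$\frac{\Psi(z)\,e^{-U(z)/\delta}}{g(z)}=O\big(e^{-U(1/2)/\delta}\big)+\delta\int_z^{1/2}\frac{M+O(\theta)}{g|V_0|}\,e^{-U/\delta}\,d\zeta .$$

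The right side is $O(\delta^{3/2})$, so there is no exit while $|z|\le\sqrt\delta$. All later exits, including those through $z=-H_3$, are strict. This gives continuity.

For $z\le-\sqrt\delta$, Laplace's method shows that the right side equals

$$2\delta^{3/2}\Big(M(0,e^\Xi)\int_{z/\sqrt\delta}^\infty e^{-2u^2}du+o(1)\Big).$$

When $\Xi=\Xi_j$, the function $\Psi$ thus has the sign of $M(0,e^{\Xi_j})$. The factor $e^{U/\delta}$ brings $|\Psi|$ to $\delta$ at $z=o(1)$. ∎

**Lemma 6.3.** *Suppose that an orbit from $\mathcal S$ leaves $\mathcal T$ through $\Psi=\delta$ at $z=-H$, with $H\in[H_1,H_2]$. Then it returns transversally to the strip $\{z=\frac12,\ |\Psi|<\delta\}$. On its return, $\Xi$ has changed by $J(H)+o(1)$.*

*Proof.* During a time $O(\delta\ln\frac1\delta)$ in which $z$ stays bounded, $y$ and $\ln x$ change by $o(1)$. So $y=H^2-\frac12+o(1)$ during such a time, and

$$\delta\dot z=H^2-z^2+o(1),\qquad \delta\Psi=H^2-z^2+o(1). \tag{6.6}$$

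While $z\le-H/2$, equation (6.2) gives $\delta\dot\Psi\ge H\Psi/2$. In particular $\Psi>0$, so (6.6) keeps $z\ge-H-o(1)$ and keeps $\delta\Psi$ bounded. Hence $z$ reaches $-H/2$ within time $O(\delta\ln\frac1\delta)$.

The first relation in (6.6) then brings $z$ to $0.9H>\frac12$ within time $O(\delta)$, and keeps it in $[0.9H,H+o(1)]$. There (6.2) gives $\delta\dot\Psi\le-H\Psi$ as long as $\Psi\ge\delta$. So the orbit re-enters $\mathcal T$ within time $O(\delta\ln\frac1\delta)$. By (6.6), it does so at $z=H+o(1)$.

During this jump $\Xi$ changes by $J(H)+o(1)$. Afterwards the orbit stays in $\mathcal T$ until $z=\frac12$, and $\Xi$ changes by $O(\delta)$. ∎

### 6.3. Proof of Theorem 2.1

Fix a small $\theta$. Let $\mathcal K\subset\mathcal S$ be the compact set of points to which Lemma 6.3 applies, and let $\mathcal P$ be the return map. It is continuous and injective on $\mathcal K$. By Lemma 6.2, $\mathcal K$ does not meet the line $\Xi=\Xi_2$. It therefore splits into disjoint compact sets $\mathcal K_0\subset\{\Xi<\Xi_2\}$ and $\mathcal K_1\subset\{\Xi>\Xi_2\}$.

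Call a path in $\mathcal S$ *crossing* if it joins the sides $\Xi=\Xi_1$ and $\Xi=\Xi_3$. We claim that, for $i=0,1$, every crossing path has a subpath in $\mathcal K_i$ whose image under $\mathcal P$ is a crossing path.

For $i=0$, take a subpath which joins $\Xi=\Xi_1$ to $\Xi=\Xi_2$ within $\{\Xi\le\Xi_2\}$. Along it, the exit point from $\mathcal T$ moves continuously from the face $\Psi=\delta$, near $z=0$, to the face $\Psi=-\delta$. These faces are connected within the exit set only through the end $z=-H_3$. So there is a subpath in $\mathcal K_0$ along which $H$ runs from $H_1$ to $H_2$.

By Lemma 6.3 and the inequalities $J(H_1)>1$ and $J(H_2)<-1$, the image of this subpath joins $\{\Xi>\Xi_3\}$ to $\{\Xi<\Xi_1\}$ within the strip. A further subpath is therefore mapped onto a crossing path. The case $i=1$ is the same, and the claim is proved.

Iterating the claim, we realize every finite word in $\{0,1\}$ as an itinerary. By compactness, the itinerary map from

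$$\{P:\ \mathcal P^jP\in\mathcal K_0\cup\mathcal K_1\ \text{ for all } j\in\mathbb Z\}$$

to $\{0,1\}^{\mathbb Z}$ is continuous and onto. The return times are bounded, so the flow has positive entropy.

Papini and Zanolin [17] proved that, for a continuous map on two disjoint compact subsets of a planar rectangle, the claimed property implies that each periodic itinerary is realized by a periodic point. This gives the periodic solutions.

For fixed $\theta$, the construction uses only transversal crossings and strict inequalities along compact families of finite orbit segments. It therefore persists under small changes of $(\alpha,a,\varepsilon)$. All these orbits have small $\sigma$, so by Proposition 4.1 they are complete positive solutions of (1.1). They are smooth by parabolic regularity. Finally, $(\alpha,a,\varepsilon)\to(\alpha_*,a_*,0)$ as $\theta\to0$. ∎

## 7. The Lorenz attractor

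We use the following theorem of Capiński, Turaev and Zgliczyński [4].

**Theorem 7.1.** *For a nonempty open set of parameters $(p_0,q_0)$, the Shimizu–Morioka system*

$$\dot x=y,\qquad \dot y=x(1-z)-p_0y,\qquad \dot z=-q_0z+x^2 \tag{7.1}$$

*has a Lorenz attractor.*

*Proof of Theorem 2.2.* **Step 1. The limit $\varepsilon\to0$.** Let

$$E=\varepsilon aD+\varepsilon^2ae_0\operatorname{diag}(-\tfrac12,-\tfrac12,1),\qquad W=\varepsilon W_0.$$

Near $n=e_3$ we use the coordinates $u=(n_1/n_3,n_2/n_3)$. The flow commutes with $u\mapsto-u$. Hence $\dot\sigma$ is even in $u$ and $\dot u$ is odd in $u$.

Let $F_0(\sigma)$ be the value of $\dot\sigma$ at $u=0$, and fix real numbers $q_1$ and $\rho$. At $\varepsilon=\sigma=\varrho=0$, the Jacobian of $(F_0,F_0')$ with respect to $(\varrho,\sigma)$ is invertible, since $BK\ne0$. At $\sigma=\varrho=0$, both $F_0$ and $F_0'$ are $O(\varepsilon^2)$. We can therefore choose $\sigma_\varepsilon$ and $\varrho$, both $O(\varepsilon^2)$ and depending regularly on $(\varepsilon,a)$, such that

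$$F_0(\sigma_\varepsilon)=0,\qquad F_0'(\sigma_\varepsilon)=-\varepsilon^2q_1 .$$

The fields $Wn$, $P_nEn$ and $P_nE^2n$ are exactly linear in the coordinates $u$. For $\sigma=O(\varepsilon^2)$ and $a=a_*+O(\varepsilon^2)$, equation (4.2) thus gives $\dot u=\mathbf A(\sigma)u+O(\varepsilon^2|u|^3)$, where

$$\mathbf A(\sigma_\varepsilon)=\varepsilon(W_0+a\lambda D)+\varepsilon^2\beta_0I+O(\varepsilon^3),\qquad \mathbf A'(\sigma)=\varepsilon a_*\lambda_1D+O(\varepsilon^2),\qquad \beta_0=\tfrac14a_*^2b-\tfrac32e_0 .$$

For all $a$ near $a_*$ we have $\varepsilon^{-1}\mathbf A_{21}(\sigma_\varepsilon)=\frac12(a\lambda-1)+O(\varepsilon^2)$. By the implicit function theorem, we can choose $a=a_*+O(\varepsilon^2)$ so that $\mathbf A_{21}(\sigma_\varepsilon)=\varepsilon^3\rho$.

Now set

$$u_1=\varepsilon x,\qquad u_2=\varepsilon^2(y-\beta_0x),\qquad \sigma=\sigma_\varepsilon+\varepsilon^2z,$$

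and take $\varepsilon^2t$ as the new time. On this scale, (4.1) gives

$$\dot\sigma-F_0(\sigma)=B\Big(\varepsilon a_*u_1u_2+\varepsilon^2\big(\tfrac14a_*^2\Gamma-\tfrac32a_*e_0\big)u_1^2\Big)+O(\varepsilon^5).$$

As $\varepsilon\to0$, the rescaled vector field converges on bounded sets, with any prescribed number of derivatives, to

$$\dot x=y,\qquad \dot y=(\rho-\beta_0^2-\ell z)x+2\beta_0y,\qquad \dot z=-q_1z-Kz^2+Ba_*xy+\varsigma x^2. \tag{7.2}$$

Here

$$\varsigma=B\big(\tfrac14a_*^2\Gamma-\tfrac32a_*e_0-a_*\beta_0\big)=\tfrac14Ba_*^2\,(\Gamma-b/\lambda).$$

This number is independent of $e_0$, and it is positive by Proposition 5.1.

**Step 2. The Shimizu–Morioka limit.** Take $(p_0,q_0)$ from Theorem 7.1. For small $\theta>0$, choose $e_0$, $q_1$ and $\rho$ so that

$$2\beta_0=-\theta p_0,\qquad q_1=\theta q_0,\qquad \rho=\beta_0^2+\theta^2 .$$

Then $e_0>0$, because $b>0$. Since $\ell\varsigma>0$, we may substitute

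$$x=\frac{\theta^{3/2}\tilde x}{\sqrt{\ell\varsigma}},\qquad y=\frac{\theta^{5/2}\tilde y}{\sqrt{\ell\varsigma}},\qquad z=\frac{\theta^2\tilde z}\ell,\qquad \tilde t=\theta t .$$

System (7.2) becomes (7.1) plus $\theta$ times a fixed polynomial vector field. By persistence, it has a Lorenz attractor for small $\theta$.

Fix such a $\theta$. By persistence again, the reduced system (4.1)–(4.2) has a Lorenz attractor for every small $\varepsilon$, and for all nearby $(\alpha,a,\kappa)$. Its trapping region lies where the cutoffs of Section 4 are inactive. Proposition 4.1 and the last assertion of Lemma 4.2 transfer the attractor, and its attraction property, to (1.1). ∎
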